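\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remarks}[lemma]{Remarks}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Orderable groups and Banach property (T)]{Orderable subgroups of Roelcke precompact groups and Banach property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 22A25, 22D55; Secondary 03C66, 20F60, 46B07}

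\begin{abstract}
We show that every Roelcke precompact Polish group $G$ has property (T) with respect to all superreflexive Banach spaces. Moreover, the smallest cocompact normal subgroup of $G$ has a Kazhdan set of two elements which serves for all these spaces at once. Neither the number two nor the class of spaces (among classes closed under finite representability) can be improved. The proof uses an embedding of $\Aut(\Q,<)$ which detects invariant vectors, together with a construction of left-orderable groups with a relative fixed point property. The embedding also shows that, in the theorems of Evans--Tsankov and Ibarluc\'ia, the free group can be replaced by any countable left-orderable group, and by no other countable group.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
A topological group $G$ is \emph{Roelcke precompact} if each neighbourhood $U$ of the identity satisfies $G=UFU$ for some finite $F$. The Polish groups of this kind are the automorphism groups of $\aleph_0$-categorical metric structures \cite{BT}. Among them are the closed oligomorphic permutation groups, the unitary group of $\ell^2$, and the automorphism group of a standard probability space. We write $G^\circ$ for the intersection of the kernels of the continuous homomorphisms from $G$ to compact groups.

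Following work of Bekka \cite{Bekka} and Tsankov \cite{Tsa}, Evans and Tsankov \cite{ET} proved that a non-archimedean, Roelcke precompact Polish group $G$ has property (T), and that $G^\circ$ has a Kazhdan set of two elements. Ibarluc\'ia \cite{Iba} removed the hypothesis that $G$ be non-archimedean; his theorem is the closest predecessor of ours. Both proofs find a free subgroup of $G^\circ$ on which every unitary representation of $G^\circ$ without invariant vectors is a multiple of the regular representation. They depend on orthogonal decompositions and on Kesten's theorem, and so on the geometry of Hilbert space.

Here we consider representations on Banach spaces, in the spirit of Bader, Furman, Gelander and Monod \cite{BFGM}. Call $Q\sub G$ a \emph{Kazhdan set for the Banach space $E$} if, for every isometric representation $\pi$ of $G$ on $E$, there is a constant $C$ such that
\begin{equation}\label{eq:T}
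 \dist(\xi,E^G)\le C\sup_{q\in Q}\norm{\pi(q)\xi-\xi}\qquad\text{for all }\xi\in E,
\end{equation}
where $E^G$ is the space of invariant vectors. Say that $G$ has \emph{property $(T_E)$} if $Q$ can be taken compact. Recall that $E$ is \emph{superreflexive} if every space finitely representable in $E$ is reflexive or, equivalently \cite{Enflo}, if $E$ has an equivalent uniformly convex norm.

\begin{theorem}\label{main}
Suppose that $G$ is a Roelcke precompact Polish group. There are $f,g\in G^\circ$ and a compact set $Q\sub G$ such that, for every superreflexive Banach space $E$, the set $\{f,g\}$ is a Kazhdan set of $G^\circ$ for $E$, and $Q$ is a Kazhdan set of $G$ for $E$.

If $E$ is uniformly convex, the constants in \eqref{eq:T} depend only on its modulus of convexity, and not on $G$ or $\pi$. For superreflexive $E$, the inequalities also hold for representations that are not isometric, with constants depending on $\pi$.
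\end{theorem}

For Hilbert spaces this is property (T) as obtained in \cite{ET,Iba}. We do not know of an earlier proof for superreflexive spaces even when $G=\Aut(\Q,<)$, and even with a compact set in place of $\{f,g\}$. One consequence is a Kazhdan projection in the style of Lafforgue \cite{Laf}.

\begin{corollary}\label{proj}
For every representation $\pi$ of $G^\circ$ on a superreflexive space $E$, the powers of $\frac13(1+\pi(f)+\pi(g))$ converge in operator norm, exponentially fast, to a projection onto $E^{G^\circ}$.
\end{corollary}

A single element is never a Kazhdan set of $G^\circ$, unless all unitary representations of $G^\circ$ are trivial (Remarks~\ref{final}). The class of spaces is also best possible, in the following sense.

\begin{theorem}\label{sharp}
For a Banach space $E$, the following are equivalent:
\begin{enumerate}
\item $E$ is superreflexive;
\item every Roelcke precompact Polish group has property $(T_X)$ for every Banach space $X$ finitely representable in $E$;
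\item $\Aut(\Q,<)$ has property $(T_X)$ for every such $X$.
\end{enumerate}
\end{theorem}

The proof of Theorem~\ref{main} has two independent ingredients. The first reduces the problem to a single group.

\begin{theorem}\label{embed}
Suppose that $G$ is a non-compact, Roelcke precompact Polish group. There is an embedding of topological groups $\rho\colon\Aut(\Q,<)\to G^\circ$ such that, in every isometric representation of $G^\circ$ on a reflexive space, each vector fixed by the image of $\rho$ is fixed by $G^\circ$.
\end{theorem}

This determines which groups can take the place of the free group in \cite[Theorem~1.3]{ET} and in the main theorem of \cite{Iba}.

\begin{corollary}\label{LO}
A countable group $\Gamma$ is left-orderable if and only if, for every non-compact, Roelcke precompact Polish group $G$, it embeds in $G^\circ$ so that every unitary representation of $G^\circ$ without non-zero invariant vectors restricts to a multiple of the regular representation of $\Gamma$. For such an embedding, $\Gamma$ acts freely on $G/V$ whenever $V\le G$ is open and of infinite index.
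\end{corollary}

It would now suffice to have a non-trivial left-orderable group with Banach property (T). As far as we know, the existence of such a group is open even for Hilbert spaces (see \cite{LeM}). Our second ingredient is a relative version, which is enough for our purpose.

\begin{theorem}\label{relative}
Every countable left-orderable group $\Lambda$ is contained in a left-orderable group $\Gamma=\ip{\gamma_1,\gamma_2}$ with the following property. If $\Gamma$ acts by affine isometries on a uniformly convex space $E$ and $\xi\in E$, then $\Lambda$ fixes a point $\xi'$ with
\[ \norm{\xi-\xi'}\le C\max_{i=1,2}\norm{\gamma_i\xi-\xi}. \]
Given $\Gamma$, the constant $C$ depends only on the modulus of convexity of $E$.
\end{theorem}

Theorem~\ref{embed} is proved in Section~2, along with Corollary~\ref{LO}. It is an Ehrenfeucht--Mostowski construction \cite{EM}, carried out with an iterated ultrapower. The idea of assembling an $\aleph_0$-categorical structure from a directed system of suitably independent submodels is taken from \cite{Iba}; we obtain the independence from a minimal idempotent ultrafilter rather than from stability theory.

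Theorem~\ref{relative} is proved in Section~3. We alternate a step which improves almost invariance with a step which reduces the number of generators. This is the scheme of the zig-zag construction of expanders \cite{RVW}, adapted to uniformly convex spaces by Mendel and Naor \cite{MN} and to iterated wreath products by Rozenman, Shalev and Wigderson \cite{RSW}. Those constructions use finite graphs and finite groups, while we must avoid torsion. Our substitute for their base graph is an estimate for integer matrices of small rank, Proposition~\ref{rank}. Its proof gains a constant factor at each of many successive averagings, an idea that comes from work on higher rank groups by Lafforgue \cite{Laf}, Oppenheim \cite{Opp}, and de~Laat and de~la~Salle \cite{dLdlS}. Section~4 contains the proofs of Theorem~\ref{main}, Corollary~\ref{proj} and Theorem~\ref{sharp}.

\subsection*{Notation}
Banach spaces may be real or complex. Representations are linear and strongly continuous, and we often write $g\xi$ for $\pi(g)\xi$. For an action by isometries, put $\ell_\xi(g)=\norm{g\xi-\xi}$ and $\ell_\xi(S)=\sup_{g\in S}\ell_\xi(g)$. The function $\ell_\xi$ is subadditive and invariant under inversion. Commutators are $[g,h]=ghg^{-1}h^{-1}$. Throughout, $H=\Aut(\Q,<)$, with the topology of pointwise convergence on the discrete set $\Q$, and $H_I$ is the pointwise stabilizer of $I\sub\Q$.

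\subsection{Background}
We use two facts about a Roelcke precompact Polish group $G$. The first is due to Ben Yaacov \cite{BY}; see also \cite[\S1.3]{Iba}.

\begin{lemma}\label{Gcirc}
The group $G^\circ$ is Roelcke precompact and $G/G^\circ$ is compact.
\end{lemma}

It follows that $(G^\circ)^\circ=G^\circ$, because $(G^\circ)^\circ$ is normal in $G$ with compact quotient. If $G$ is non-archimedean, every continuous homomorphism from $G$ to a finite-dimensional unitary group has an open kernel of finite index. Thus our $G^\circ$ agrees with that of \cite{ET}.

For the second fact, see \cite[\S2]{BT} and \cite[\S\S1--2]{BY}. Our reference for continuous logic is \cite{BBHU}.

\begin{lemma}\label{structure}
Let $d\le1$ be a compatible left-invariant metric on $G$, and let $M$ be the completion of $(G,d)$, with the left action of $G$. Then $M$ can be made into an $\aleph_0$-categorical metric structure, in a countable relational language, such that $\Aut(M)=G$ as topological groups. Every continuous $G$-invariant scalar function on $M^k$ is a definable predicate, that is, a uniform limit of formulas.
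\end{lemma}

A non-empty bounded subset of a reflexive space has non-empty, relatively weakly open subsets of arbitrarily small diameter \cite{Nam}. We call this \emph{fragmentability}. It implies that the weak and norm topologies agree on each orbit of a group of linear isometries. Hence the dual of an isometric representation on a reflexive space, defined by $\ip{\xi,g\eta}=\ip{g^{-1}\xi,\eta}$, is again strongly continuous (see \cite{Meg}).

Left-orderability passes to subgroups, extensions, unrestricted direct products and ultraproducts (see \cite{CR}). Subgroups of $H$ are left-orderable. Conversely, a countable left-ordered group $\Gamma$ embeds in $H$ so as to act freely on $\Q$, since the lexicographic order on $\Gamma\times\Q$ is isomorphic to $\Q$.

Finally, \eqref{eq:T} implies the condition used in \cite{BFGM}, that $E/E^G$ has no almost invariant vectors. Indeed, suppose $\norm{q\xi-\xi-\zeta}\le\eps$ with $\zeta\in E^G$. Summing translates by powers of $q$ gives $\norm{q^n\xi-\xi-n\zeta}\le n\eps$ for all $n$. So $\norm\zeta\le\eps$ and $\norm{q\xi-\xi}\le2\eps$.

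\section{Idempotent ultrafilters and copies of $\Aut(\Q,<)$}

By Lemma~\ref{Gcirc}, in proving Theorem~\ref{embed} we may replace $G$ by $G^\circ$. So we assume until the end of that proof that $G=G^\circ\ne\{1\}$. In particular, $G$ is not compact. Let $d$ and $M$ be as in Lemma~\ref{structure}.

Let $\beta G$ be the semigroup of ultrafilters on the set $G$, with product given by
\[ \lim_{g\to pq}\Phi(g)=\lim_{u\to p}\lim_{v\to q}\Phi(uv). \]
Every left ideal of $\beta G$ contains a minimal left ideal, and every minimal left ideal contains an idempotent \cite[Chapter~2]{HS}. An isometric representation of $G$ on a reflexive space extends to an action of $\beta G$ by linear contractions, where $q\xi$ is the weak limit of $g\xi$ as $g\to q$. The weak closure of $G\xi$ is then $\{q\xi:q\in\beta G\}$.

The next lemma is a form of the Jacobs--de~Leeuw--Glicksberg decomposition; compare \cite{Ber}.

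\begin{lemma}\label{idem}
There is an idempotent $p\in\beta G$ such that:
\begin{enumerate}
\item $\lim_{u\to p}d(1,u)>0$;
\item in every isometric representation of $G$ on a reflexive space $E$, and for every $\xi\in E$, the vector $p\xi$ is the unique invariant vector in the weak closure of $G\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
A precompact Polish group is compact, so $(G,d)$ has an infinite $2c$-separated subset for some $c>0$. A non-principal ultrafilter concentrated on this subset belongs to
\[ \mathcal L=\{q\in\beta G:\lim_{u\to q}d(g,u)\ge c\text{ for all }g\in G\}. \]
As $d$ is left-invariant, $\mathcal L$ is a left ideal. Let $p$ be an idempotent in a minimal left ideal contained in $\mathcal L$. Then (1) holds.

Let $X$ be the weak closure of the orbit of $p\xi$. For each $q\in\beta G$ there is $r\in\beta G$ with $rqp=p$. So $p\xi$ lies in the weak orbit closure of every point of $X$, and $X$ is a minimal $G$-flow in the weak topology. Hence any non-empty relatively weakly open subset of $X$ has finitely many translates that cover $X$. By fragmentability, $X$ is norm compact. The action on $X$ is thus given by a continuous homomorphism to the compact group of isometries of $X$. This is trivial as $G=G^\circ$, so $p\xi$ is invariant.

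Now let $\zeta$ be any invariant vector in the weak closure of $G\xi$, and let $\eta\in E^*$. Since $\zeta$ is invariant, $\ip{\zeta,\eta}=\ip{\zeta,p\eta}$. Since $p\eta$ is invariant, by the previous paragraph, $\ip{\zeta,p\eta}=\ip{\xi,p\eta}$. This determines $\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{embed}]
We construct an action of $H$ on a separable model of the theory of $M$.

\smallskip\noindent\textit{Step 1: an ultrapower.}
For a non-empty finite set $I=\{t_1<\dots<t_k\}\sub\Q$, define an ultrafilter $p_I$ on $G^I$ by
\begin{equation}\label{eq:pI}
 \lim_{X\to p_I}\Phi(X_{t_1},\dots,X_{t_k})
 =\lim_{u_1\to p}\cdots\lim_{u_k\to p}\Phi(u_1,u_1u_2,\dots,u_1\cdots u_k).
\end{equation}
If $\Phi$ does not depend on $X_{t_k}$, the innermost limit can be dropped. If it does not depend on $X_{t_i}$, where $i<k$, then $u_i$ and $u_{i+1}$ occur only through their product, and the two limits merge into one because $p^2=p$. So $p_J$ projects to $p_I$ whenever $I\sub J$. Choose an ultrafilter $\U$ on $G^\Q$ which projects to every $p_I$, and let $M^\U$ be the metric ultrapower.

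Let $N_I\sub M^\U$ consist of the classes $[F]$ of those functions $F\colon G^\Q\to M$ which depend only on the coordinates in $I$ and are \emph{equivariant}: $F(gX)=gF(X)$, where $(gX)_t=gX_t$. Clearly $N_I\sub N_J$ for $I\sub J$. Put $N_\infty=\bigcup_IN_I$. It contains the elements $x_t=[X\mapsto X_t]$, for $t\in\Q$.

Each $N_I$ satisfies the Tarski--Vaught test in $M^\U$. To see this, take a formula $\psi(x,\bar y)$, a tuple $[\bar F]$ from $N_I$, and $\eps>0$. For one point $X$ in each $G$-orbit on $G^I$, choose $F(X)\in M$ with
\[ \psi(F(X),\bar F(X))\le\inf_x\psi(x,\bar F(X))+\eps. \]
As $G$ acts freely on $G^I$, we can extend $F$ equivariantly. As $\psi$ is $G$-invariant, the inequality then holds for all $X$. By \L o\'s's theorem, $[F]\in N_I$ is the required witness.

\smallskip\noindent\textit{Step 2: the embedding.}
For $h\in H$, put $h[F]=[X\mapsto F(X\circ h)]$. The right side of \eqref{eq:pI} does not involve the values of the $t_i$. So this is a well-defined action of $H$ on $N_\infty$ which preserves the values of all formulas. We have $hN_I=N_{hI}$ and $hx_t=x_{ht}$, and $H_I$ fixes $N_I$ pointwise. In particular, all $H$-orbits are countable.

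Close $\{x_t:t\in\Q\}$ under the action of $H$ and under a choice of witnesses as in Step~1, for a countable dense set of formulas and for rational $\eps$. This gives a countable $H$-invariant set $D\sub N_\infty$ whose closure $N$ is a separable elementary substructure of $M^\U$. The group $H$ acts on $N$ by automorphisms, and the action is continuous since points of $D$ have open stabilizers.

By $\aleph_0$-categoricity there is an isomorphism $\theta\colon N\to M$. Let $\rho(h)=\theta h\theta^{-1}\in G$. For $s<t$, the distance $d(x_s,x_t)$ is the positive constant $\lim_{u\to p}d(1,u)$. So if $\rho(h_n)\to1$, then for each $t$ we eventually have $h_nt=t$. Thus $\rho$ is a topological embedding.

\smallskip\noindent\textit{Step 3: invariant vectors.}
Consider an isometric representation of $G$ on a reflexive space $E$, and let $\xi\in E$ and $\eta\in E^*$. The orbit maps of $\xi$ and $\eta$ are uniformly continuous on $(G,d)$, so they extend to continuous equivariant maps $x\mapsto x\xi$ and $x\mapsto x\eta$ on $M$. By Lemma~\ref{structure},
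\[ \varphi(y,x)=\ip{y\xi,x\eta} \]
is a definable predicate. We use the same letter for its interpretations in $M^\U$ and $N$.

\smallskip\noindent\textit{Claim:} If $x\in N_I$, $y\in N_J$ and $\max I<\min J$, then $\varphi(y,x)=\ip{p\xi,\eta}$.

\smallskip
Write $x=[F]$ and $y=[F']$, and regard $F,F'$ as functions on $G^I$, $G^J$. Apply \eqref{eq:pI} to $I\cup J$, calling the variables $u_1,\dots,u_k,v_1,\dots,v_l$. By equivariance of $F'$, the value $\varphi(y,x)$ is the iterated limit of
\[ \ip{\,u_1\cdots u_kv_1F'(1,v_2,\dots,v_2\cdots v_l)\xi,\ F(u_1,\dots,u_1\cdots u_k)\eta\,}. \]
The limits in $v_l,\dots,v_2$ replace $F'(1,v_2,\dots,v_2\cdots v_l)\xi$ by a fixed vector $\xi'$ in the weak closure of $G\xi$. The limit in $v_1$ replaces $v_1\xi'$ by $p\xi'$, which equals $p\xi$ by Lemma~\ref{idem}(2). As $p\xi$ is invariant, what remains is $\ip{p\xi,\eta}$, whatever the values of the $u_i$. This proves the claim.

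\smallskip
Suppose now that $\xi$ is fixed by $\rho(H)$. Let $o=\theta^{-1}(1_G)\in N$. For every $h\in H$,
\[ \varphi(ho,o)=\ip{\rho(h)\xi,\eta}=\ip{\xi,\eta}. \]
Let $\eps>0$. Since $\varphi$ is uniformly continuous, there is $x\in D$ so close to $o$ that $|\varphi(hx,x)-\ip{\xi,\eta}|<\eps$ for all $h$. Take $I$ with $x\in N_I$, and $h$ with $\max I<\min hI$. The claim gives $|\ip{p\xi,\eta}-\ip{\xi,\eta}|<\eps$. As $\eps$ and $\eta$ were arbitrary, $\xi=p\xi$, which is invariant.
\end{proof}

Inside $H$, a single element suffices to detect invariant vectors.

\begin{lemma}\label{mixing}
Suppose $z\in H$ has no fixed point in $\Q$. In an isometric representation of $H$ on a reflexive space $E$, every vector fixed by $z$ is fixed by $H$.
\end{lemma}

\begin{proof}
By the Ryll-Nardzewski fixed point theorem, the closed convex hull of each $H_I$-orbit contains an $H_I$-fixed vector. So the vectors fixed by $H_I$ for some finite $I$ are dense in $E$, and likewise in $E^*$. Let $\xi'\in E$ be fixed by $H_I$ and $\eta'\in E^*$ by $H_J$. Then
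\[ \Phi(gI,g'J)=\ip{g\xi',g'\eta'}\qquad(g,g'\in H) \]
is a well-defined $H$-invariant function of a pair of finite sets. Thus $\Phi(I',J')$ depends only on how $I'$ and $J'$ are interlaced.

We show that $\Phi$ is constant on disjoint pairs. It is enough to show that $\Phi(I',J')$ does not change when we interchange points $a\in I'$ and $b\in J'$ which are adjacent in $I'\cup J'$. Choose rationals $c_0<c_1<\cdots$ between $a$ and $b$. Let $I_m$ be $I'$ with $a$ replaced by $c_{2m}$, and let $J_n$ be $J'$ with $b$ replaced by $c_{2n+1}$. Then $\Phi(I_m,J_n)$ takes one of the two values in question when $m\le n$, and the other when $m>n$. Also $\Phi(I_m,J_n)=\ip{\xi_m,\eta_n}$ for bounded sequences $\xi_m$ and $\eta_n$. On passing to weakly convergent subsequences, we see that the two iterated limits agree. So the two values are equal.

Let $\xi$ be fixed by $z$, and let $h\in H$. Each $z$-orbit in $\Q$ is strictly monotone, so for large $n$ both $z^nI$ and $hz^nI$ are disjoint from $J$. For such $n$ we have $\ip{z^n\xi'-hz^n\xi',\eta'}=0$. As $z^n\xi=\xi$, this gives
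\[ |\ip{\xi-h\xi,\eta'}|\le2\norm{\xi-\xi'}\,\norm{\eta'}. \]
Letting $\xi'\to\xi$ and using the density of the vectors $\eta'$, we get $h\xi=\xi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{LO}]
Suppose $\Gamma$ is left-orderable. Embed it in $H$ so that it acts freely on $\Q$, and compose with $\rho$. By \cite[Theorem~4.2 and Section~5]{Tsa}, every unitary representation of $H$ is a direct sum of representations $\ell^2(\Q^{[k]})$, $k\ge0$, where $\Q^{[k]}$ is the set of $k$-element subsets of $\Q$. If we start from a representation of $G^\circ$ without non-zero invariant vectors, then $k=0$ does not occur, by Theorem~\ref{embed}. For $k\ge1$ the action of $\Gamma$ on $\Q^{[k]}$ is free, since an element which preserves a finite set fixes its minimum. So we obtain a multiple of the regular representation. For the converse, take $G=H$.

Let $V\le G$ be open and of infinite index. If $G^\circ$ had a finite orbit on $G/V$, it would fix a point, as $(G^\circ)^\circ=G^\circ$. Being normal, it would then act trivially, and the compactness of $G/G^\circ$ would make $G/V$ finite. So $\ell^2(G/V)$ has no non-zero $G^\circ$-invariant vector, and is a multiple of the regular representation of $\Gamma$. As $\Gamma$ is torsion-free, no non-identity element of $\Gamma$ fixes a non-zero vector in it. Hence $\Gamma$ acts freely on $G/V$.
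\end{proof}

\section{Constructing orderable groups with rigid subgroups}

In this section groups are discrete and act by affine isometries on a uniformly convex space $E$. We fix $\delta\in(0,1)$, depending only on the modulus of convexity, such that
\begin{equation}\label{eq:uc}
 \norm v,\norm w\le r\ \text{ and }\ \norm{v-w}\ge r/32
 \quad\Longrightarrow\quad \Bigl\lVert\frac{v+w}2\Bigr\rVert\le(1-\delta)r.
\end{equation}

The first lemma says that if a large ball moves a point only a little, then the generators move some nearby point much less. It is important that the radius of the ball does not depend on the number of generators.

\begin{lemma}\label{amplify}
Let $S$ be a finite symmetric set of affine isometries of $E$ containing the identity, and let $m>64/\delta$ be an integer. If $\ell_\xi(S^m)\le\alpha$, then there is $\eta\in E$ with $\norm{\eta-\xi}\le\alpha$ and $\ell_\eta(S)\le\alpha/32$.
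\end{lemma}

\begin{proof}
We may assume $\alpha>0$. Let $r_k$ be the least radius of a closed ball containing $S^k\xi$; this is attained as $E$ is reflexive. We have $0=r_0\le r_1\le\dots\le r_m\le\alpha$, so $r_{k+1}-r_k\le\alpha/m$ for some $k<m$. Let $\eta$ be the centre of a ball of radius $r=r_{k+1}$ containing $S^{k+1}\xi$. Then $\norm{\eta-\xi}\le\alpha$.

For $s\in S$, every point of $S^k\xi$ is within $r$ of both $\eta$ and $s\eta$. Suppose $\norm{s\eta-\eta}>\alpha/32$. Then $r\ge\alpha/64$. By \eqref{eq:uc}, every point of $S^k\xi$ is within $(1-\delta)r$ of the midpoint of $\eta$ and $s\eta$. So $\alpha/m\ge r-r_k\ge\delta\alpha/64$, a contradiction.
\end{proof}

\begin{lemma}\label{variance}
Let $\omega$ be a random vector in $E$, taking finitely many values, all of norm at most $r$. If $\Ex\norm{\omega-\Ex\omega}\ge r/4$, then $\norm{\Ex\omega}\le(1-\delta/16)r$.
\end{lemma}

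\begin{proof}
Let $\omega'$ be an independent copy of $\omega$. Then $\Ex\norm{\omega-\omega'}\ge r/4$ by convexity, and $\norm{\omega-\omega'}\le2r$. So $\norm{\omega-\omega'}\ge r/8$ with probability at least $1/16$. Now apply \eqref{eq:uc} and the inequality $\norm{\Ex\omega}\le\Ex\norm{(\omega+\omega')/2}$.
\end{proof}

For $n\ge1$, let $A_n$ be the additive group of $n^3\times n^3$ integer matrices, and let $e_{ij}$ be the matrix units. Let $D_n\sub A_n$ be the set of matrices with entries in $\{0,1\}$. Let $B_n\sub A_n$ be the set of products $xy^{\mathsf T}$, where $x$ and $y$ are $n^3\times n$ matrices with entries in $\{0,1,\dots,2^n\}$. Note that $ke_{ij}\in B_n$ for $0\le k\le2^n$, and that
\begin{equation}\label{eq:count}
 |B_n|\le(2^n+1)^{2n^4}\le2^{4n^5},\qquad |D_n|=2^{n^6}.
\end{equation}
Although $B_n$ is much smaller than $D_n$, it controls $D_n$ with an absolute constant.

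\begin{proposition}\label{rank}
There is $n_1$, depending only on $\delta$, such that for all $n\ge n_1$, all actions of $A_n$ by affine isometries of $E$, and all $\xi\in E$,
\[ \ell_\xi(D_n)\le3\,\ell_\xi(B_n). \]
\end{proposition}

\begin{proof}
Put $R=2^n$ and $\eps=\ell_\xi(B_n)$. Write the action as $a\cdot\xi$, and let $\lambda$ be its linear part. Let $x,y$ be random $n^3\times n$ matrices, all of whose entries are independent and uniform in $\{0,\dots,R-1\}$. Set
\[ \eta=\Ex\bigl[(xy^{\mathsf T})\cdot\xi\bigr], \]
so that $\norm{\eta-\xi}\le\eps$. We shall show that, for large $n$,
\begin{equation}\label{eq:unit}
 \ell_\eta(e_{ij})\le n^{-6}\eps\quad\text{for all }i,j.
\end{equation}
Each element of $D_n$ is a sum of at most $n^6$ matrix units, so this gives $\ell_\eta(D_n)\le\eps$, and hence $\ell_\xi(D_n)\le3\eps$.

Fix $e=e_{ij}$. Put $v=e\cdot\xi-\xi$ and $T=\frac1R\sum_{k=0}^{R-1}\lambda(ke)$. Then $\norm v\le\eps$, and $Tv=\frac1R((Re)\cdot\xi-\xi)$ has norm at most $\eps/R$. As $A_n$ is abelian,
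\[ e\cdot\eta-\eta=\Ex\bigl[\lambda(xy^{\mathsf T})v\bigr]. \]
By convexity, it suffices to bound this expectation when all rows of $y$ other than the $j$th are fixed. Fix them, and consider the martingale
\[ \omega_l=\Ex\bigl[\lambda(xy^{\mathsf T})v\mid y_{j1},\dots,y_{jl}\bigr],\qquad 0\le l\le n. \]
Each value of $\omega_l$ is a convex combination of vectors $\lambda(a)v$. Therefore
\begin{equation}\label{eq:omega}
 \norm{\omega_l}\le\eps\quad\text{and}\quad\norm{T\omega_l}\le\eps/R.
\end{equation}

Let $1\le l\le n$. Increasing the entry $x_{il}$ by one adds to $xy^{\mathsf T}$ the matrix $b+y_{jl}e$, where $b=\sum_{j'\ne j}y_{j'l}e_{ij'}$ is fixed. So $\lambda(b+y_{jl}e)\omega_l$ is the same average as $\omega_l$, except that $x_{il}$ ranges over $\{1,\dots,R\}$. It follows that
\begin{equation}\label{eq:shift}
 \norm{\lambda(b+y_{jl}e)\omega_l-\omega_l}\le2\eps/R.
\end{equation}
Fix $y_{j1},\dots,y_{j,l-1}$ as well, and let $\Ex'$ be the average over $y_{jl}$. Then $\Ex'\omega_l=\omega_{l-1}$ and $\Ex'\lambda(b+y_{jl}e)=\lambda(b)T$. By \eqref{eq:shift} and \eqref{eq:omega},
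\begin{align}
 \norm{\omega_{l-1}}
 &\le\norm{\Ex'\lambda(b+y_{jl}e)\omega_l}+2\eps/R\notag\\
 &\le\Ex'\norm{\omega_l-\omega_{l-1}}+\norm{T\omega_{l-1}}+2\eps/R\notag\\
 &\le\Ex'\norm{\omega_l-\omega_{l-1}}+3\eps/R.\label{eq:step}
\end{align}

Let $r_l$ be the largest norm of a value of $\omega_l$. Suppose that some value of $\omega_{l-1}$ has norm greater than $(1-\delta/16)r_l$, and so greater than $r_l/2$. For this value, Lemma~\ref{variance} gives $\Ex'\norm{\omega_l-\omega_{l-1}}<r_l/4$, and then \eqref{eq:step} gives $r_l<12\eps/R$. Since $r_{l-1}\le r_l$, we have in all cases
\[ r_{l-1}\le\max\{(1-\delta/16)r_l,\ 12\eps/R\}. \]
As $r_n\le\eps$, we conclude that $\norm{\omega_0}\le\eps\max\{(1-\delta/16)^n,\,12\cdot2^{-n}\}$. This is at most $n^{-6}\eps$ once $n$ is large in terms of $\delta$, which proves \eqref{eq:unit}.
\end{proof}

We next use the elements of $D_n$ as addresses for arbitrary group elements. The commutator device in the following lemma is due to B.~H.~Neumann and H.~Neumann \cite{NN}, and part (2) is well known (see \cite{Neu}).

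\begin{lemma}\label{encode}
Let $L$ be a left-orderable group.
\begin{enumerate}
\item Let $A$ be a free abelian group and $\tau\colon A\to L$ any function. There are a left-orderable group $L'\ge L$, a homomorphism $\beta\colon A\to L'$ and $u,w\in L'$ such that $\tau(a)=[\beta(a)^{-1}u\beta(a),w]$ for all $a\in A$.
\item If $L$ is finitely generated, it embeds in a left-orderable group with two generators.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $L\wr A=L^A\rtimes A$ for the unrestricted wreath product, in which $(a^{-1}\phi a)(b)=\phi(b+a)$. It is left-orderable, and we identify $L$ with the group of functions supported at $0$.

Let $L_1=L\wr\Z$, and let $\sigma$ be the generator $1$ of $\Z$. For $g\in L$, define $\hat g\in L^\Z$ by $\hat g(k)=g$ for $k\ge0$ and $\hat g(k)=1$ for $k<0$. The value of $[\hat g,\sigma]$ at $k$ is $\hat g(k)\hat g(k-1)^{-1}$, so $[\hat g,\sigma]=g$.

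For (1), take $L'=L_1\wr A$, with $\beta$ the inclusion of $A$. Let $u(b)=\widehat{\tau(b)}$ for all $b\in A$, and let $w$ be supported at $0$ with value $\sigma$. Then $[a^{-1}ua,w]$ is supported at $0$, where its value is $[\widehat{\tau(a)},\sigma]=\tau(a)$.

For (2), let $g_1,\dots,g_m$ generate $L$, and work in $L_1\wr\Z$, with $s$ the generator of the new copy of $\Z$. Let $u(0)=\sigma$, let $u(3^i)=\hat g_i$ for $1\le i\le m$, and let $u$ be trivial elsewhere. A sum of two powers of $3$ is never a power of $3$. So $[s^{-3^i}us^{3^i},u]$ is supported at $0$, with value $g_i$, and $L\le\ip{s,u}$.
\end{proof}

Let $\Lambda=\{h_1,h_2,\dots\}$ be a countable left-orderable group, listed with repetitions if necessary. By a \emph{system} in a group $L\ge\Lambda$ we mean a choice, for each $n\ge10$, of a homomorphism $\beta_n\colon A_n\to L$ and of elements $u_n,w_n\in L$. Given a system, let $S_n$ consist of the elements of
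\[ \beta_n(B_n)\cup\{u_n,w_n,h_1,\dots,h_n\} \]
and their inverses. Then $1\in S_n$, and $|S_n|\le2^{5n^5}$ by \eqref{eq:count}. Put
\[ m_n=\Bigl\lfloor\frac{n^6}{5(n+1)^5}\Bigr\rfloor. \]
We have $m_n\ge1$ for $n\ge10$, and $m_n\to\infty$. The set $S_{n+1}^{m_n}$ of products of $m_n$ elements of $S_{n+1}$ has at most $|D_n|$ elements.

\begin{proposition}\label{system}
There is a system in a left-orderable group $L\ge\Lambda$ such that, for all $n\ge10$,
\begin{equation}\label{eq:system}
 S_{n+1}^{m_n}\sub\{[\beta_n(a)^{-1}u_n\beta_n(a),w_n]:a\in D_n\}.
\end{equation}
\end{proposition}

\begin{proof}
Fix $k>10$. We first find a system in a left-orderable group $L^{(k)}\ge\Lambda$ which satisfies \eqref{eq:system} for $10\le n<k$. Begin with the group $\Lambda$, taking $\beta_n,u_n,w_n$ to be trivial for $n\ge k$. Then treat $n=k-1,k-2,\dots,10$ in turn. At stage $n$, the set $S_{n+1}$ is already defined, and there is a function $\tau$ from $A_n$ to the current group with $\tau(D_n)\supseteq S_{n+1}^{m_n}$. Lemma~\ref{encode}(1) supplies a larger left-orderable group together with $\beta_n,u_n,w_n$.

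Let $L$ be a non-principal ultraproduct of the groups $L^{(k)}$, with $\Lambda$ embedded diagonally and the system defined coordinatewise. Then $L$ is left-orderable. For fixed $n$, condition \eqref{eq:system} is a finite conjunction of finite disjunctions of equations, and it holds in $L^{(k)}$ for all $k>n$. So it holds in $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{relative}]
Take a system as in Proposition~\ref{system}. Since $B_n$ generates $A_n$, \eqref{eq:system} shows that $S_{n+1}\sub\ip{S_n}$. So the finitely generated group $\ip{S_{10}}$ contains every $S_n$, and hence $\Lambda$. By Lemma~\ref{encode}(2), it lies in a left-orderable group $\Gamma=\ip{\gamma_1,\gamma_2}$. Note that $\Gamma$ does not depend on $E$.

Let $\Gamma$ act on $E$ by affine isometries. Choose $n_0\ge\max\{10,n_1\}$, depending only on $\delta$, such that $m_n>64/\delta$ for all $n\ge n_0$. Suppose that $n\ge n_0$ and that $\xi_n\in E$ satisfies $\ell_{\xi_n}(S_n)\le\eps_n$. By Proposition~\ref{rank}, $\ell_{\xi_n}(\beta_n(D_n))\le3\eps_n$. So by \eqref{eq:system},
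\[ \ell_{\xi_n}(S_{n+1}^{m_n})\le2(3+1+3)\eps_n+2\eps_n=16\eps_n. \]
By Lemma~\ref{amplify}, there is $\xi_{n+1}$ with
\[ \norm{\xi_{n+1}-\xi_n}\le16\eps_n\quad\text{and}\quad\ell_{\xi_{n+1}}(S_{n+1})\le\eps_n/2. \]

Start with $\xi_{n_0}=\xi$ and $\eps_{n_0}=\ell_\xi(S_{n_0})$, and iterate with $\eps_{n+1}=\eps_n/2$. The points $\xi_n$ converge to some $\xi'$ with $\norm{\xi'-\xi}\le32\,\ell_\xi(S_{n_0})$. Each $h_i$ lies in $S_n$ for all large $n$, and so fixes $\xi'$. Thus we can take $C$ to be $32$ times the largest word length of an element of $S_{n_0}$ in the generators $\gamma_1,\gamma_2$.
\end{proof}

\section{Property (T) and superreflexivity}

We first recall why it is enough to consider isometric representations on uniformly convex spaces; the renorming is from \cite[Proposition~2.3]{BFGM}.

\begin{lemma}\label{renorm}
Every representation $\pi$ of a Roelcke precompact Polish group $G$ on a superreflexive space is isometric for some equivalent uniformly convex norm.
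\end{lemma}

\begin{proof}
By the Banach--Steinhaus theorem, $\pi$ is bounded on every sequence tending to $1$, and therefore on some neighbourhood $U$ of $1$. As $G=UFU$ with $F$ finite, $b=\sup_g\norm{\pi(g)}$ is finite. We may assume that the given norm is uniformly convex. Then $\norm\xi'=\sup_g\norm{g\xi}$ is an equivalent invariant norm. If $\norm\xi',\norm\eta'\le1$ and $\norm{\xi-\eta}'\ge\eps$, then $\norm{g\xi-g\eta}\ge\eps/b$ for every $g$. So $\norm{\cdot}'$ is uniformly convex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemmas~\ref{Gcirc} and \ref{renorm}, we need only treat isometric representations on a uniformly convex space $E$.

If $G$ is compact, then $G^\circ$ is trivial and we take $f=g=1$. Otherwise, apply Theorem~\ref{relative} to an infinite cyclic group $\Lambda=\ip z$. Regard the resulting group $\Gamma$ as a subgroup of $H$ which acts freely on $\Q$. With $\rho$ as in Theorem~\ref{embed}, put
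\[ f=\rho(\gamma_1),\qquad g=\rho(\gamma_2). \]
Let $G^\circ$ be represented on $E$, and let $\xi\in E$. By Theorem~\ref{relative}, there is a vector $\xi'$ fixed by $\rho(z)$ with $\norm{\xi-\xi'}\le C\ell_\xi(\{f,g\})$. By Lemma~\ref{mixing}, $\xi'$ is fixed by $\rho(H)$. By Theorem~\ref{embed}, it is fixed by $G^\circ$. The same group $\Gamma$ is used for all $G$, so $C$ depends only on the modulus of convexity.

The quotient map from the Polish group $G$ onto the compact group $G/G^\circ$ is open. So some compact $Q_1\sub G$ maps onto $G/G^\circ$ \cite[Chapter~IX, \S2]{Bou}. Put $Q=Q_1\cup\{f,g\}$. Let $G$ be represented on $E$, let $\xi\in E$, and put $\eps=\ell_\xi(Q)$. We have just found a $G^\circ$-fixed vector $\xi'$ within $C\eps$ of $\xi$. Then
\[ \ell_{\xi'}(G)=\ell_{\xi'}(Q_1)\le(2C+1)\eps. \]
The average of $\xi'$ over $G/G^\circ$ is a $G$-invariant vector within $(3C+1)\eps$ of $\xi$.
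\end{proof}

\begin{proof}[Proof of Corollary~\ref{proj}]
We may assume that $G^\circ$ is non-trivial, $E$ is uniformly convex and $\pi$ is isometric. By Lemma~\ref{idem}(2), applied to $G^\circ$, the map $P\xi=p\xi$ is a contractive projection onto $E^{G^\circ}$ which commutes with $\pi$. A unit vector $\xi\in\ker P$ is at distance at least $1/2$ from $E^{G^\circ}$, since $\xi=(1-P)(\xi-\zeta)$ for invariant $\zeta$. So $f$ or $g$ moves $\xi$ by at least $1/(2C)$. By uniform convexity, $\frac13(1+\pi(f)+\pi(g))$ has norm less than $1$ on $\ker P$. It is the identity on the range of $P$, and the result follows.
\end{proof}

For the converse in Theorem~\ref{sharp}, we use a spreading model in the sense of Brunel and Sucheston \cite{BS}.

\begin{proof}[Proof of Theorem~\ref{sharp}]
A space finitely representable in a superreflexive space is superreflexive, so (1) implies (2) by Theorem~\ref{main}. Clearly (2) implies (3).

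Suppose that (1) fails, and let $Y$ be a non-reflexive space finitely representable in $E$. Take a functional $y^*\in Y^*$ of norm one. Its kernel is not reflexive, so $\{y\in Y:y^*(y)=1,\ \norm y\le3\}$ is not relatively weakly compact. By the Kadec--Pe\l czy\'nski theorem \cite[Theorem~1.5.6]{AK}, this set contains a basic sequence $(y_i)$. Let $\kappa$ be its basis constant.

Order $\Omega=\{1,2,\dots\}\times(\{-\infty\}\cup\Q)$ lexicographically. Let $H$ act on $\Omega$ through the second coordinate, fixing $-\infty$. Fix a non-principal ultrafilter $\mathcal V$ on $\N$. On the vector space with basis $(e_l)_{l\in\Omega}$, put
\[ \Bigl\lVert\sum_{i=1}^ka_ie_{l_i}\Bigr\rVert
 =\lim_{n_1\to\mathcal V}\cdots\lim_{n_k\to\mathcal V}\Bigl\lVert\sum_{i=1}^ka_iy_{n_i}\Bigr\rVert
 \qquad(l_1<\dots<l_k). \]
Coordinate projections onto initial segments of $\Omega$ have norm at most $\kappa$, so those onto intervals have norm at most $2\kappa$. The functional $\Sigma$ which sums the coefficients has norm at most $1$. In particular, the formula defines a norm. The completion $Z$ is finitely representable in $Y$, and so in $E$. The group $H$ acts on $Z$ by linear isometries, and the action is continuous because finitely supported vectors have open stabilizers. Let $X\sub Z$ be the closed linear span of the vectors
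\[ e_{n,-\infty}+\tfrac1n\,e_{n,q}\qquad(n\ge1,\ q\in\Q). \]
This is an $H$-invariant subspace.

We show that $X^H=\{0\}$. Let $\zeta\in X^H$. Let $\zeta_n$ be its projection onto the interval $\{n\}\times\Q$, and let $a_n$ be its coefficient at $(n,-\infty)$. Then $\zeta_n$ is invariant. Approximate it by a finitely supported vector $\zeta'$ on the same interval, and let $h\in H$ move the support of $\zeta'$ entirely to the right of itself. Then
\[ \norm{\zeta'}\le\kappa\norm{\zeta'-h\zeta'}\le2\kappa\norm{\zeta'-\zeta_n}. \]
Letting $\zeta'\to\zeta_n$ gives $\zeta_n=0$. The relation $a_n=n\Sigma(\zeta_n)$ holds for the vectors spanning $X$, and so on all of $X$. Thus $a_n=0$ as well. The projections onto the first $n$ blocks of $\Omega$ converge strongly to the identity, so $\zeta=0$.

On the other hand, $\xi_n=e_{n,-\infty}+\frac1ne_{n,0}$ lies in $X$, and satisfies $\norm{\xi_n}\ge\Sigma(\xi_n)\ge1$ and $\ell_{\xi_n}(H)\le6/n$. So \eqref{eq:T} fails for every $Q\sub H$, and (3) fails.
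\end{proof}

\begin{remarks}\label{final}
(1) Suppose that $G^\circ$ has a non-trivial unitary representation, as it does whenever $G$ is non-archimedean and non-compact. Then it has a non-zero one, $\pi$ say, without non-zero invariant vectors. As $(G^\circ)^\circ=G^\circ$, this has no non-zero finite-dimensional subrepresentation, so $\pi\otimes\bar\pi$ has no non-zero invariant vector. But if $\xi$ is an approximate eigenvector of $\pi(h)$, then $\xi\otimes\bar\xi$ is almost fixed by $h$. So no singleton $\{h\}$ is a Kazhdan set of $G^\circ$.

(2) The compact set $Q$ cannot in general be taken finite, as the circle group shows. The proof of Theorem~\ref{main} does show that $Q_1\cup\{f,g\}$ is a Kazhdan set of $G$ for all superreflexive spaces whenever the image of $Q_1$ is one for $G/G^\circ$. So $G$ has a finite such set if and only if $G/G^\circ$ does. For Hilbert spaces, this is in \cite{Iba}.

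(3) Non-trivial type cannot replace superreflexivity in Theorem~\ref{main}: apply Theorem~\ref{sharp} to James's non-reflexive space of type~$2$ \cite{James}. Nor can reflexivity, although it suffices in Section~2. Consider $H$ acting on the $\ell^2$-sum of the spaces $\ell^k(\Q)$, $k=2,3,\dots$. There is no non-zero invariant vector. A compact set $Q\sub H$ defines a locally finite graph on $\Q$, with edges $\{t,qt\}$ for $q\in Q$; let $d_Q$ be the graph distance. The function $t\mapsto\max\{0,1-d_Q(0,t)/m\}$ has finite support and norm at least $1$. For large $k$, each element of $Q$ moves it by at most $2/m$ in $\ell^k(\Q)$.

(4) The elements $f,g$ do not freely generate a free group, and we have not tried to optimize the constant $C$. We do not know whether the free generators constructed in \cite{ET} or \cite{Iba} form a Kazhdan set for all superreflexive spaces.
\end{remarks}

\end{document}
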